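\documentclass[11pt]{amsart}
\usepackage[margin=2.75cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\one}{\mathbf 1}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\sE}{\mathsf E}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ind}{Ind}
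\DeclareMathOperator{\Corep}{Corep}

\title[Sharp bounds for intermediate subfactors]
{Sharp bounds for intermediate subfactors and subalgebras of connected algebra objects}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Intermediate subfactor; $Q$-system; biprojection; Gaussian binomial
coefficient; left coideal subalgebra}
\subjclass[2020]{Primary 46L37, 18M05; Secondary 16T05, 47A63}

\begin{document}
\begin{abstract}
We prove that an irreducible subfactor of finite index $I$ has fewer than
$7.372\,I^{\frac14\log_2I}$ intermediate subfactors.  The previous general
bounds were exponential in $I$.  Both the coefficient $\frac14$ and the
multiplicative constant $7.3719\ldots$ are optimal, and at index $2^n$ the
exact maximum is the number of subspaces of $\mathbb F_2^n$.  The result holds
for the subalgebras of any connected separable algebra $X$ in a unitary tensor
category.  For such $X$ we also replace the bound $2^{D-1}$ of
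Azzouz--Ghosh--Palcoux, where $D=\dim\End(X)$, by $D^{\frac14\log_2D+O(1)}$,
again with optimal leading coefficient.  Applications include Kac algebras and
irreducible inclusions of $C^*$-algebras.  Without unitarity, we show that a
semisimple complex Hopf algebra of dimension $h$ has at most $h^{\sqrt h}$ left
coideal subalgebras.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The intermediate subfactors of an irreducible inclusion $N\subset M$ of finite
index $I$ form a lattice $\cL(N\subset M)$, and every subgroup lattice of a
finite group arises in this way.  Watatani \cite{Watatani} proved that the
lattice is finite.  Its size was bounded by $I^{2I^2}$ by Longo \cite{Longo}
and by $9^I$ by Bakshi--Das--Liu--Ren \cite{BDLR}, who also gave a
quasi-polynomial bound when $N'\cap M_1$ is abelian.  Azzouz--Ghosh--Palcoux
\cite[Theorem~1.3]{AGP} recently showed that a connected Frobenius algebra $X$
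in a Hom-finite monoidal category has at most $2^{\dim\End(X)-1}$ separable
Frobenius subalgebras.  This gives $2^{I-1}$ for subfactors.  They also observe
that estimates for spherical codes give $2^{(0.802+o(1))I}$
\cite[\S10]{AGP}.

For finite groups the correct order of growth is far smaller.  It was found by
Borovik--Pyber--Shalev \cite{BPS}, and the optimal constant was obtained by
Fusari--Spiga \cite{FS} and, for intervals, by Palcoux--Spiga \cite{PS}.  This
paper shows that the optimal bound for groups holds for all irreducible
subfactors.

Logarithms are to base two.  For real $I\geq1$, put
\begin{equation}\label{eq:G}
 \cG(I):=\sum_{r=0}^\infty\ \prod_{i=0}^{r-1}\frac{I-2^i}{2^r-2^i},
 \qquad
 c_2:=\prod_{j\geq1}(1-2^{-j})^{-1}\sum_{z\in\ZZ}2^{-z^2}=7.3719688\ldots
\end{equation}
When $I=2^n$ with $n$ an integer, the series terminates and counts the
subspaces of $\mathbb F_2^n$.  For an algebra object $X$, let $\cL(X)$ be the
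set of all its unital subalgebras, up to equivalence over $X$.

\begin{theorem}[Sharp index bound]\label{thm:index}
Let $X$ be a connected separable algebra in a unitary tensor category, of
dimension $I=d(X)$.  Then
\[
 |\cL(X)|\leq\cG(I)<c_2\,I^{\frac14\log I}.
\]
Equality holds in the first inequality if and only if $X$ is the direct sum of
the elements of an elementary abelian $2$-group of invertible objects.
\end{theorem}

This is proved in \S\ref{sec:index}, where we also bound all integer moments
of the dimensions of the subalgebras (Theorem~\ref{thm:moments}).

\begin{corollary}[Intermediate subfactors]\label{cor:subfactor}
Every irreducible finite-index $\mathrm{II}_1$ subfactor satisfies
\[
 |\cL(N\subset M)|\leq\cG([M:N])<c_2\,[M:N]^{\frac14\log[M:N]}.
\]
The first bound is attained at every index $2^n$.  Neither $\frac14$ nor,
with $\frac14$ fixed, the constant $c_2$ can be decreased.
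\end{corollary}

For example, the maximum at index $16$ is $67$, where the index bound of
\cite{AGP} gives $2^{15}$.

The dimension of $\End(X)$ never exceeds $d(X)$
\cite[Proposition~10.7]{AGP}, and it can be much smaller.  Our second result
depends only on this parameter.

\begin{theorem}[Endomorphism bound]\label{thm:rank}
There is an absolute constant $C$ such that every connected separable algebra
$X$ in a unitary tensor category satisfies
\[
 |\cL(X)|\leq D^{\frac14\log D+C},\qquad D:=\dim_{\CC}\End(X).
\]
The coefficient $\frac14$ is optimal.
\end{theorem}

Azzouz--Ghosh--Palcoux ask whether their bound can be made subexponential in
positive tensor categories \cite[\S12.6, Question~2]{AGP}.
Theorem~\ref{thm:rank} answers this for connected algebras in unitary
categories.  They also bound the number of left coideal subalgebras of a
semisimple Hopf algebra of dimension $h$ by $2^{h-1}$, making a theorem of
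Etingof--Walton \cite{EW} effective.  We improve this as follows.

\begin{theorem}[Semisimple Hopf algebras]\label{thm:hopf}
A semisimple Hopf algebra $H$ over $\CC$ of dimension $h$ has at most
$h^{\lfloor\sqrt h\rfloor}$ left coideal subalgebras.  If $\Corep(H)$ admits a
unitary structure, as it does for a Kac algebra, the number is at most
$\cG(h)$.
\end{theorem}

The proof for groups in \cite{PS} counts generating tuples.  When both
$N'\cap M_1$ and $M'\cap M_2$ are noncommutative, there is no evident finite set
from which to draw generators.  We replace the tuples by a positive operator
$K_k\in\End(X)^{\otimes k}$.  For a group, $K_k(g_1,\ldots,g_k)$ is the
probability that two independent random subproducts of $g_1,\ldots,g_k$
coincide.  The traces $\Tr(K_k^s)$ satisfy the Pascal recursion for Gaussian
binomial coefficients as an inequality, and $\Tr(K_k^k)$ is asymptotically at
least $|\cL(X)|$.

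Several ingredients have earlier sources.  Random subproducts go back to
Erd\H os--R\'enyi \cite{ER}, and Moore--Russell \cite{MR} use subsets of tensor
factors in a similar way for the hidden subgroup problem.  The operator $W$
from which $K_k$ is built plays the part of a multiplicative unitary, and its
fixed-vector equation is the pre-subgroup equation of
Baaj--Blanchard--Skandalis \cite{BBS}.  The successive tests in
Proposition~\ref{prop:lower} follow an idea of Ettinger--H\o yer--Knill
\cite{EHK}.

\S\ref{sec:setting} recalls the two products on $\End(X)$, and
\S\ref{sec:W} studies $W$.  A trace inequality is proved in
\S\ref{sec:trace}.  \S\S\ref{sec:index}--\ref{sec:rank} contain the proofs of
Theorems~\ref{thm:index} and~\ref{thm:rank}.  The applications occupy
\S\S\ref{sec:hopf}--\ref{sec:subfactors}, and \S\ref{sec:scope} records what
remains open.

\section{Setting and terminology}\label{sec:setting}

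\subsection{Connected $Q$-systems}

A unitary tensor category is a rigid $C^*$-tensor category with simple unit,
direct sums and subobjects.  All adjoints are written $x^*$.  An algebra
$(X,m,e)$ is \emph{connected} if $\Hom(\one,X)=\CC e$.  In a unitary tensor
category every connected Frobenius algebra is separable
\cite[Lemma~9.3]{AGP}, and every separable algebra is isomorphic to a
$Q$-system \cite[Theorem~4.13]{GYZ}.  We may therefore assume in
\S\S\ref{sec:setting}--\ref{sec:rank} that $X$ is connected and
\[
 e^*e=1,\qquad (m\otimes1)(1\otimes m^*)=m^*m=(1\otimes m)(m^*\otimes1).
\]
Put $A:=\End(X)$, $D:=\dim A$ and $I:=d(X)$.  Passing to range projections
identifies $\cL(X)$ with the set of orthogonal projections $p\in A$ such that
\begin{equation}\label{eq:subalgebra}
 pe=e,\qquad pm(p\otimes p)=m(p\otimes p).
\end{equation}

\subsection{Convolution}

The following facts are standard in the Fourier analysis of subfactors; see
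\cite{Liu,JLW}.  We recall them in our normalization.  The \emph{convolution}
\[
 x\star y:=m(x\otimes y)m^*\qquad(x,y\in A)
\]
is associative with unit $ee^*$.  It preserves positivity, and
$(x\star y)^*=x^*\star y^*$.

The morphism $R:=m^*e$ makes $X$ self-dual.  Since $x\star1$ is an
endomorphism of the right $X$-module $X$, connectedness makes it the scalar
$R^*(x\otimes1)R$.  Likewise $1\star x$ is the scalar $R^*(1\otimes x)R$.
Computing $1\star x\star1$ in two ways shows that these scalars agree.  Hence
$R$ is a standard solution of the conjugate equations \cite{LR}, and the common
value is the categorical trace $\Tr(x)$.  This is a faithful positive trace
with $\Tr(1)=I$, and
\begin{equation}\label{eq:conv-trace}
 x\star1=1\star x=\Tr(x)1,\qquad \Tr(x\star y)=\Tr(x)\Tr(y).
\end{equation}

Let $x^\vee$ be the transpose of $x$ with respect to $R$.  By standardness,
$\vee$ is a linear involution which commutes with $*$, preserves $\Tr$ and
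reverses composition.  The Frobenius relations give
\begin{equation}\label{eq:reciprocity}
 (x\star y)^\vee=y^\vee\star x^\vee,\qquad
 \Tr\bigl(z(x\star y)\bigr)=\Tr\bigl(y(x^\vee\star z)\bigr).
\end{equation}

Let $B=\{\hat x:x\in A\}$ be a second copy of the vector space $A$, with
\[
 \hat x\,\hat y:=\widehat{x\star y},\qquad
 \hat x^*:=\widehat{(x^*)^\vee},\qquad
 \tau(\hat x):=e^*xe,\qquad \kappa(\hat x):=\widehat{x^\vee}.
\]
Let $\cH$ be $A$ with the inner product $\langle x,y\rangle=\Tr(x^*y)$.  The
algebra $A$ acts on $\cH$ by left multiplication and $B$ acts by left
convolution.  By \eqref{eq:reciprocity}, both are faithful
$*$-representations.  Thus $B$ is a $C^*$-algebra, $\kappa$ is a
$*$-antiautomorphism, and $\tau$ is a faithful tracial state with
\begin{equation}\label{eq:plancherel}
 \tau(\hat x^*\hat y)=\Tr(x^*y).
\end{equation}
We write $t:=\Tr\otimes\tau$ for the trace on $\cM:=A\otimes B$.  Tensor powers
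of a trace are denoted by the same symbol.

\section{The canonical contraction}\label{sec:W}

Choose an orthonormal basis $(a_i)$ of $\cH$ and define
\[
 W:=\sum_ia_i^*\otimes\hat a_i\in A\otimes B,\qquad w:=\tfrac12(1+W).
\]
For every $x\in A$,
\begin{equation}\label{eq:slices}
 (\Tr(x\,\cdot)\otimes\id)W=\hat x,\qquad
 (\id\otimes\tau(\hat x\,\cdot))W=x^\vee.
\end{equation}
In particular, $W$ does not depend on the basis.

\begin{lemma}\label{lem:W}
We have $\|W\|\leq1$, $t(W^*W)=D$, and
$W^*=(\id\otimes\kappa)W=(\vee\otimes\id)W$.
\end{lemma}

\begin{proof}
Give $\Hom(X\otimes X,X)$ the inner product $\langle u,v\rangle=\Tr(vu^*)$.
Define linear maps from $\cH\otimes\cH$ to this space by
\[
 \alpha(\eta\otimes\eta'):=m(\eta\otimes\eta'),\qquad
 \beta(\xi\otimes\xi'):=\xi'\,m(\xi\otimes1).
\]
The second identity in \eqref{eq:conv-trace} says that $\alpha$ is an isometry,
and the first shows that $\beta$ is an isometry.  By \eqref{eq:slices},
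\[
 \langle\xi\otimes\xi',W(\eta\otimes\eta')\rangle
 =\Tr\bigl(\xi'^*\,((\eta\xi^*)\star\eta')\bigr)
 =\langle\beta(\xi\otimes\xi'),\alpha(\eta\otimes\eta')\rangle.
\]
So $W=\beta^*\alpha$ is a contraction.  The trace formula follows from
\eqref{eq:plancherel}.  The formulas for $W^*$ follow because $(a_i^*)$ and
$(a_i^\vee)$ are also orthonormal bases.
\end{proof}

We shall repeatedly use two consequences of contractivity.  First, a vector
fixed by a contraction is fixed by its adjoint.  Second,
\begin{equation}\label{eq:lazy}
 w^*w\leq\tfrac12(1+\operatorname{Re}W).
\end{equation}

For $p\in\cL(X)$, put
\[
 d_p:=\Tr(p),\qquad \pi_p:=\hat p/d_p\in B,\qquad
 \sigma_p:=p\otimes\pi_p\in\cM.
\]
The first two parts of the next lemma are the familiar properties of
biprojections \cite{Bisch,Landau}.

\begin{lemma}\label{lem:biprojection}
Let $p\in\cL(X)$ and $x,y\in A$.
\begin{enumerate}[label=\textup{(\roman*)}]
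\item $p\bigl((px)\star y\bigr)=(px)\star(py)$, and
$(px)\star p=p\star(px)=\Tr(px)\,p$.
\item $\pi_p$ is a projection, $\tau(\pi_p)=1/d_p$, and $p^\vee=p$.
\item $W\sigma_p=\sigma_pW=(1\otimes\pi_p)W(p\otimes1)
=(p\otimes1)W(1\otimes\pi_p)=\sigma_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The positive element $p\star p$ is at most $p\star1=d_p$, and it is supported
in $p$ by \eqref{eq:subalgebra}.  Its trace is $d_p^2$, so $p\star p=d_pp$.
The squared norm of $pm(p\otimes(1-p))$ is therefore
$\Tr\bigl(p(p\star(1-p))\bigr)=0$.  The same argument applies on the other
side, giving the exchange relations
\[
 pm(p\otimes1)=m(p\otimes p)=pm(1\otimes p).
\]
Together with \eqref{eq:conv-trace}, they imply (i).

The element $\pi_p$ is idempotent.  By \eqref{eq:slices} it is the slice of $W$
by the state $\Tr(p\,\cdot)/d_p$, so it has norm at most one and is
self-adjoint.  This is equivalent to $p^\vee=p$.  Also $\tau(\hat p)=e^*pe=1$.

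For (iii), apply $\Tr(x\,\cdot)\otimes\id$ to $W\sigma_p$,
$(1\otimes\pi_p)W(p\otimes1)$ and $(p\otimes1)W(1\otimes\pi_p)$.  The results
are $\widehat{px}\,\pi_p$, $\pi_p\,\widehat{px}$ and $\widehat{xp}\,\pi_p$.
Each equals $\Tr(px)\pi_p$ by (i), after taking adjoints in $A$ in the last
case.  Finally, $W\sigma_p=\sigma_p$ implies $W^*\sigma_p=\sigma_p$.
\end{proof}

Part (iii) holds with $w$ in place of $W$ as well.

\section{A trace inequality}\label{sec:trace}

For real $c\in[-1,1]$ one has $(1+c)^s\leq1+sc+(2^s-1-s)c^2$.  We need the
following noncommutative version.

\begin{lemma}\label{lem:trace}
Let $\Tr$ be a faithful positive trace on a finite-dimensional $C^*$-algebra.
Let $K$ be positive and invertible, and let $T=T^*$ satisfy $-K\leq T\leq K$.
For every integer $s\geq1$,
\[
 \Tr\bigl((K+T)^s\bigr)\leq
 \Tr(K^s)+s\Tr(K^{s-1}T)+(2^s-1-s)\Tr(K^{s-2}T^2).
\]
\end{lemma}

\begin{proof}
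Write $T=K^{1/2}CK^{1/2}$ with $C=C^*$ and $\|C\|\leq1$, and put
\[
 \Omega:=\Tr(K^{s-2}T^2)=\Tr(K^{s-1}CKC).
\]
It suffices to show that each of the $2^s-1-s$ words in $(K+T)^s$ having
$r\geq2$ letters $T$ has trace of modulus at most $\Omega$.

If $u,v\geq1$ and $u+v=s$, then
\begin{equation}\label{eq:two-letters}
 \Tr(K^uCK^vC)\leq\Omega.
\end{equation}
To see this, expand in the spectral projections $E_\lambda$ of $K$.  The weights
$\Tr(E_\lambda CE_\mu C)$ are nonnegative and symmetric, and
$\lambda^u\mu^v+\lambda^v\mu^u\leq\lambda^{s-1}\mu+\lambda\mu^{s-1}$.

The function $F(z)=K^{uz/2}CK^{vz/2}$ has operator norm at most one on
$\operatorname{Re}z=0$.  On $\operatorname{Re}z=1$ its $2$-norm is at most
$\Omega^{1/2}$, by \eqref{eq:two-letters}.  The three-lines theorem for
Schatten norms, applied at $z=2/q$, gives
\begin{equation}\label{eq:interpolation}
 \|K^{u/q}CK^{v/q}\|_q\leq\Omega^{1/q}\qquad(q\geq2).
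\end{equation}

A word with $r\geq2$ letters $T$ has the same trace as
\[
 \prod_{i=1}^rK^{b_i/2}CK^{b_{i+1}/2}
\]
for some integers $b_i\geq1$ with sum $s$, where $b_{r+1}=b_1$.  Put
$q_i=2s/(b_i+b_{i+1})$.  Then $q_i\geq2$ and $\sum_i1/q_i=1$.  Apply
\eqref{eq:interpolation} to the $i$th factor with $u=q_ib_i/2$ and
$v=q_ib_{i+1}/2$, which are at least one and have sum $s$.  H\"older's
inequality bounds the trace of the product by $\Omega$.
\end{proof}

\section{The index bound}\label{sec:index}

\subsection{The recursion}

Let $w_i\in A^{\otimes k}\otimes B$ denote $w$ placed in the $i$th copy of $A$
and in $B$, and define $W_i$ similarly.  Let $\sE=\id\otimes\tau$ be the slice
map removing $B$.  Put
\[
 y_k:=w_k\cdots w_1,\qquad K_k:=\sE(y_k^*y_k)\in A^{\otimes k},\qquad
 \mu_{k,s}:=\Tr(K_k^s),
\]
with $y_0=1$.  Each $y_k$ is a contraction.  By
Lemma~\ref{lem:biprojection}(iii), $y_k$ fixes the projection
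$p^{\otimes k}\otimes\pi_p$ on both sides.  Consequently
\begin{equation}\label{eq:K-lower}
 K_k\geq\sE\bigl(y_k^*(p^{\otimes k}\otimes\pi_p)y_k\bigr)
 =\frac{p^{\otimes k}}{d_p}\qquad(p\in\cL(X)).
\end{equation}
Taking $p=1$ shows that $K_k$ is invertible.  We have $\mu_{0,s}=1$ and
$\mu_{k,0}=I^k$.

\begin{proposition}[Pascal inequality]\label{prop:pascal}
For integers $k\geq0$ and $s\geq1$,
\[
 \mu_{k+1,s}\leq2^{-s}I\,\mu_{k,s}+(1-2^{-s})\,\mu_{k,s-1}.
\]
\end{proposition}

\begin{proof}
Write $y=y_k$ and $K=K_k$, and put
\[
 T_0:=\sE(y^*W_{k+1}y)\in A^{\otimes k}\otimes A,\qquad
 T:=\operatorname{Re}T_0.
\]
Lemma~\ref{lem:W} and \eqref{eq:lazy} give
\[
 -K\otimes1\leq T\leq K\otimes1,\qquad
 K_{k+1}\leq\tfrac12(K\otimes1+T).
\]
We claim that the partial traces over the last factor satisfy
\begin{equation}\label{eq:partial}
 (\id\otimes\Tr)(T)=1,\qquad
 (\id\otimes\Tr)(T^2)\leq\sE\bigl((yy^*)^2\bigr)\leq K.
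\end{equation}

By \eqref{eq:slices}, $(\Tr\otimes\id)W=I\pi_1$, where $\pi_1$ belongs to the
subalgebra $p=1$.  Since $y$ fixes $1\otimes\pi_1$, we get
$(\id\otimes\Tr)(T_0)=I\tau(\pi_1)=1$.  This proves the first identity.

For $Z\in A^{\otimes k}\otimes A$, let $\hat Z\in A^{\otimes k}\otimes B$ be
obtained by applying $x\mapsto\hat x$ to the last factor.  By
\eqref{eq:plancherel},
\begin{equation}\label{eq:module-norm}
 (\id\otimes\Tr)(Z^*Z)=\sE(\hat Z^*\hat Z).
\end{equation}
This element is unchanged when $\vee$ is applied to the last factor of $Z$,
because $\vee$ is unitary on $\cH$.

The $w_i$ involve distinct copies of $A$, the map $\kappa$ reverses products,
and $(\id\otimes\kappa)w=w^*$.  Hence $(\id\otimes\kappa)y=y^*$.  The invariance
just noted then gives $\sE(yy^*)=\sE(y^*y)=K$.  Write
$y=\sum_ju_j\otimes b_j$, so that $y^*=\sum_ju_j\otimes\kappa(b_j)$.
Traciality of $\tau$ and \eqref{eq:slices} yield
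\[
 \hat T_0=\sum_{j,l}u_j^*u_l\otimes\kappa(b_lb_j^*)
 =\sum_{j,l}u_j^*u_l\otimes\kappa(b_j)^*\kappa(b_l)=yy^*.
\]
Moreover $T_0^*=(\id\otimes\vee)T_0$, by Lemma~\ref{lem:W}.  It follows from
\eqref{eq:module-norm} that
\[
 (\id\otimes\Tr)(T_0T_0^*)=(\id\otimes\Tr)(T_0^*T_0)
 =\sE\bigl((yy^*)^2\bigr)\leq\sE(yy^*)=K.
\]
As $T^2\leq\frac12(T_0^*T_0+T_0T_0^*)$, this proves \eqref{eq:partial}.

The function $Z\mapsto\Tr(Z^s)$ is increasing on positive elements.
Lemma~\ref{lem:trace} and \eqref{eq:partial} now give
\[
 2^s\mu_{k+1,s}\leq\Tr\bigl((K\otimes1+T)^s\bigr)
 \leq I\mu_{k,s}+s\mu_{k,s-1}+(2^s-1-s)\mu_{k,s-1}.\qedhere
\]
\end{proof}

\subsection{Detecting the subalgebras}

\begin{proposition}\label{prop:lower}
For every integer $u$,
\[
 \sum_{p\in\cL(X)}d_p^{\,u}\leq\liminf_{k\to\infty}\mu_{k,k-u}.
\]
\end{proposition}

\begin{proof}
Take finitely many distinct $p_1,p_2,\ldots\in\cL(X)$, ordered by nondecreasing
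trace $d_j=\Tr(p_j)$.  If $i<j$, then $p_j\not\leq p_i$, so $\Tr(p_ip_j)<d_j$.
Put
\[
 q_j:=p_j^{\otimes k},\qquad c_j:=(1-q_1)\cdots(1-q_{j-1}),\qquad
 v_j:=c_jq_j.
\]
Since $v_jv_j^*=c_jc_j^*-c_{j+1}c_{j+1}^*$, we have $\sum_jv_jv_j^*\leq1$.
Since $q_j-v_j=\sum_{i<j}c_iq_iq_j$, we have
\[
 \|q_j-v_j\|_2\leq\sum_{i<j}\Tr(p_ip_j)^{k/2}\leq\varepsilon_kd_j^{k/2},
\]
where $\varepsilon_k\to0$ exponentially fast.  For large $k$,
\eqref{eq:K-lower} gives
\[
 \Tr(v_j^*K_kv_j)\geq d_j^{-1}\|q_jv_j\|_2^2
 \geq(1-\varepsilon_k)^2d_j^{k-1},
\]
while $\|v_j\|_2^2\leq d_j^k$.  By Jensen's inequality, for $s\geq1$,
\[
 \mu_{k,s}\geq\sum_j\Tr(v_j^*K_k^sv_j)
 \geq\sum_j\frac{\Tr(v_j^*K_kv_j)^s}{\|v_j\|_2^{2s-2}}
 \geq(1-\varepsilon_k)^{2s}\sum_jd_j^{k-s}.
\]
Take $s=k-u$.  Then $(1-\varepsilon_k)^{2s}\to1$, and the claim follows.
\end{proof}

\subsection{Solving the recursion}

Write
\[
 \qb kr:=\prod_{i<r}\frac{2^k-2^i}{2^r-2^i},\qquad
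 (I)_r:=\prod_{i<r}(I-2^i),\qquad
 \gamma_r:=\prod_{j=1}^r(1-2^{-j}),
\]
so that $\prod_{i<r}(2^r-2^i)=2^{r^2}\gamma_r$ and $\gamma_\infty>0$.

\begin{theorem}[Moment bound]\label{thm:moments}
For every integer $u$,
\[
 \sum_{p\in\cL(X)}d_p^{\,u}\leq
 \sum_{r=0}^\infty2^{ru}\prod_{i=0}^{r-1}\frac{I-2^i}{2^r-2^i}.
\]
\end{theorem}

\begin{proof}
Put $g_{k,s}:=\sum_r\qb kr(I)_r2^{-rs}$.  The identity
$\qb{k+1}r=\qb k{r-1}+2^r\qb kr$ gives
\begin{equation}\label{eq:model}
 g_{k+1,s}=\sum_r\qb kr(I)_r2^{-rs}\bigl((I-2^r)2^{-s}+2^r\bigr)
 =2^{-s}Ig_{k,s}+(1-2^{-s})g_{k,s-1}.
\end{equation}
In particular $g_{0,s}=1$ and $g_{k,0}=I^k$.  Proposition~\ref{prop:pascal} and
induction on $k$ show that $\mu_{k,s}\leq g_{k,s}$ for all $k,s\geq0$.

As $k\to\infty$, the numbers $\qb kr2^{-rk}$ increase to
$2^{-r^2}\gamma_r^{-1}$.  Also $|(I)_r|\leq I^r2^{r^2/2}$.  By dominated
convergence, $g_{k,k-u}$ tends to the series in the statement, which converges
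absolutely.  Apply Proposition~\ref{prop:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
The case $u=0$ of Theorem~\ref{thm:moments} is $|\cL(X)|\leq\cG(I)$.

To estimate $\cG(I)$, put $g'_{k,s}:=\sum_r\qb krI^r2^{-rs}$.  As in
\eqref{eq:model}, $g'_{k+1,s}=2^{-s}Ig'_{k,s}+g'_{k,s-1}$.  Also $g'_{0,s}=1$
and $g'_{k,0}\geq I^k$, so $g_{k,s}\leq g'_{k,s}$ by induction.  With
$n=\log I$, letting $k=s\to\infty$ gives
\[
 \cG(I)\leq\sum_{r\geq0}\frac{2^{r(n-r)}}{\gamma_r}
 <\frac{2^{n^2/4}}{\gamma_\infty}\sum_{r\in\ZZ}2^{-(r-n/2)^2}
 \leq c_2\,2^{n^2/4}.
\]
The last step is the one used in \cite{PS}: by Poisson summation, the periodic
function $x\mapsto\sum_r2^{-(r-x)^2}$ has positive Fourier coefficients, so it
is largest at $x=0$.

Suppose that $|\cL(X)|=\cG(I)$, and put $\Delta_{k,s}:=g_{k,s}-\mu_{k,s}\geq0$.
Then $\Delta_{k,k}\to0$ by Proposition~\ref{prop:lower}.  On the other hand,
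$\Delta_{k+1,k+1}\geq(1-2^{-k-1})\Delta_{k,k}$ by Proposition~\ref{prop:pascal}.
Since $\gamma_\infty>0$, we get $\Delta_{1,1}=\Delta_{2,2}=0$.

Now $\mu_{1,1}=t(w^*w)=(I+2+D)/4$ and $g_{1,1}=(I+1)/2$.  Thus $D=I$, that is,
$t(W^*W)=t(1)$, and the contraction $W$ is unitary.  Next, $\Delta_{2,2}=0$
forces equality in Proposition~\ref{prop:pascal} for $k=1$ and $s=2$.  By
\eqref{eq:partial} this requires $t((ww^*)^2)=t(ww^*)$, so $ww^*$ is a
projection.  The spectrum of $W$ therefore lies in $\{\pm1\}$.  Hence $W=W^*$,
and $\vee$ is the identity by Lemma~\ref{lem:W}.

As $\vee$ reverses products, $A$ is commutative.  So $X$ is a sum of $D$
pairwise nonisomorphic self-dual simple objects, whose dimensions add up to
$D$.  They are all invertible.  By \eqref{eq:conv-trace}, $m$ is nonzero on the
tensor product of any two of them, so they form an elementary abelian
$2$-group.  Conversely, if $X$ has this form, the same nonvanishing shows that
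its subalgebras correspond to the subgroups, and there are $\cG(I)$ of these.
\end{proof}

\section{The endomorphism bound}\label{sec:rank}

The proof of Theorem~\ref{thm:rank} measures the information about $p$ carried
by $k$ copies of $\sigma_p$.  The first copy carries at most $\log D$ bits, and
the bound for each further copy is about two bits lower than for the previous
one.  When this decrease stops, the copies already at hand suffice to produce
new ones, so little information remains.

We assume $D\geq2$ and put $n:=\log D$ and $\ell:=\lceil n\rceil$.  The set
$\cL(X)$ is finite by Theorem~\ref{thm:index}.  For $p,q\in\cL(X)$, let
\[
 f_p:=p/\sqrt{d_p}\in\cH,\qquad
 x_{pq}:=\langle f_p,f_q\rangle=\frac{\Tr(pq)}{\sqrt{d_pd_q}}.
\]
The $f_p$ are unit vectors, and $0\leq x_{pq}<1$ for $p\neq q$.  The vector
state of $f_p$ is $\Tr(p\,\cdot)/d_p$ on $A$ and $\tau(\hat p\,\cdot)$ on $B$.
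So the vector state of $f_p\otimes f_p$ on $\cM$ is $t(\sigma_p\,\cdot)$.  By
Lemma~\ref{lem:biprojection}(i), the operator $\pi_pp$ on $\cH$ is the
projection onto $\CC f_p$.  From \eqref{eq:plancherel} we get
\begin{equation}\label{eq:overlaps}
 \|pf_q\|^2=\frac{\Tr(pq)}{d_q},\qquad
 \|\pi_pf_q\|^2=\frac{\Tr(pq)}{d_p},\qquad
 t(\sigma_p\sigma_q)=x_{pq}^2.
\end{equation}

\subsection{A regular subfamily}

\begin{lemma}\label{lem:selection}
There is $\cF\subseteq\cL(X)$ with $|\cL(X)|\leq5D^2|\cF|$ and the following
properties.  First, $d_p<2d_q$ for all $p,q\in\cF$.  Second, the averages
\[
 \theta_p:=\frac1{|\cF|}\sum_{q\in\cF}x_{pq}^2,\qquad
 \theta:=\frac1{|\cF|}\sum_{p\in\cF}\theta_p
\]
satisfy $1/D\leq\theta\leq1$, and $\theta_p\geq\theta/2$ for every $p\in\cF$.
\end{lemma}

\begin{proof}
For $\mathcal S\subseteq\cL(X)$ put
$\Sigma(\mathcal S):=\sum_{p,q\in\mathcal S}x_{pq}^2$.  The Gram matrix has
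trace $|\mathcal S|$ and rank at most $D$, so
$\Sigma(\mathcal S)\geq|\mathcal S|^2/D$.

Divide $\cL(X)$ into the classes $2^i\leq d_p<2^{i+1}$, and let $\mathcal S$
contain one member of each nonempty class.  Since $x_{pq}^2\leq d_p/d_q$, we
have $\Sigma(\mathcal S)\leq5|\mathcal S|$.  Hence there are at most $5D$
nonempty classes.  Let $\cF_0$ be a largest one.

Choose a nonempty $\cF\subseteq\cF_0$ maximizing $\Sigma(\cF)/|\cF|$.  Then
\[
 |\cF|\geq\Sigma(\cF)/|\cF|\geq\Sigma(\cF_0)/|\cF_0|\geq|\cF_0|/D.
\]
Removing $p$ from $\cF$ lowers $\Sigma$ by $2|\cF|\theta_p-1$.  By maximality,
this is at least $\Sigma(\cF)/|\cF|=|\cF|\theta$.
\end{proof}

Fix such a family $\cF$.  By \eqref{eq:overlaps}, for $p,q\in\cF$ and
$\varepsilon>0$,
\begin{equation}\label{eq:balanced}
 (\|pf_q\|^2+\varepsilon)(\|\pi_pf_q\|^2+\varepsilon)
 \leq(x_{pq}+2\varepsilon)^2.
\end{equation}

\subsection{Two tests}

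Fix $k\geq0$ and put $\varepsilon:=2^{-k}$.  The algebra $\cM^{\otimes k}$ acts
on $\cH^{\otimes2k}$.  Let $F_p:=f_p^{\otimes2k}$, and let
$\omega_p=t(\sigma_p^{\otimes k}\,\cdot)$ be its vector state on
$\cM^{\otimes k}$.  Define two contractions.  The first,
$U\in\cM^{\otimes k}\otimes B$, is the product of $k$ copies of $w$ joining the
$k$ factors $A$ of $\cM^{\otimes k}$ to the extra factor $B$.  The second,
$V\in\cM^{\otimes k}\otimes A$, is the product of $k$ copies of $w$ joining the
extra factor $A$ to the $k$ factors $B$ of $\cM^{\otimes k}$.

\begin{lemma}\label{lem:tests}
Let $p,q\in\cF$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $(\omega_p\otimes\id)(U^*U)\leq\pi_p+\varepsilon(1-\pi_p)$ and
$(\omega_p\otimes\id)(V^*V)\leq p+\varepsilon(1-p)$.
\item If $U$ and $V$ act on the same extra copy of $\cH$, then
$\|VU(F_p\otimes f_q)\|\leq x_{pq}+2\varepsilon$.
\end{enumerate}
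\end{lemma}

\begin{proof}
Let $\phi$ be the vector state of $f_p$ on $A$, and define a positive map on
$B$ by $\Phi(b):=(\phi\otimes\id)(w^*(1\otimes b)w)$.  Then
$(\omega_p\otimes\id)(U^*U)=\Phi^k(1)$.  Since $(\phi\otimes\id)W=\pi_p$,
inequality \eqref{eq:lazy} gives $\Phi(1)\leq\frac12(1+\pi_p)$.  Since
$(1\otimes\pi_p)w(p\otimes1)=\sigma_p$, we have $\Phi(\pi_p)=\pi_p$.  Thus
$\Phi(1-\pi_p)\leq\frac12(1-\pi_p)$, and iteration proves the bound for $U$.
The proof for $V$ is the same, using $(\id\otimes\tau(\hat p\,\cdot))W=p$ and
$(p\otimes1)w(1\otimes\pi_p)=\sigma_p$.

For (ii), note that
$W(f_p\otimes\eta)=\sum_ia_i\otimes\bigl((f_pa_i^*)\star\eta\bigr)$.  By
Lemma~\ref{lem:biprojection}(i),
$(1\otimes p)W(f_p\otimes\eta)=W(f_p\otimes p\eta)$.  Each factor of $U$ meets a
different copy of $f_p$, so
\[
 (1\otimes p)U(F_p\otimes\eta)=U(F_p\otimes p\eta).
\]
The operator $U$ does not touch the copies of $f_p$ used by $V$.  Applying (i)
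first to $V$ and then to $U$ gives
\begin{align*}
 \|VU(F_p\otimes f_q)\|^2
 &\leq\|U(F_p\otimes pf_q)\|^2+\varepsilon\|U(F_p\otimes f_q)\|^2\\
 &\leq\|\pi_ppf_q\|^2+\varepsilon\|pf_q\|^2
   +\varepsilon\|\pi_pf_q\|^2+\varepsilon^2.
\end{align*}
Here $\|\pi_ppf_q\|^2=x_{pq}^2=\|pf_q\|^2\|\pi_pf_q\|^2$, so
\eqref{eq:balanced} applies.
\end{proof}

\subsection{Entropy estimates}

Put
\[
 \rho_k:=\frac1{|\cF|}\sum_{p\in\cF}\sigma_p^{\otimes k},\qquad
 S_k:=-t(\rho_k\log\rho_k),
\]
so that $S_0=0$.  The \emph{Holevo quantity} of a finite family of states is
the average of their relative entropies with respect to their mean.  It does
not increase when all the states are composed with the same unital completely
positive map, by monotonicity of relative entropy \cite{OP}.  Since $\sigma_p$
is a projection of trace one, $S_k$ is the Holevo quantity of the states
$t(\sigma_p^{\otimes k}\,\cdot)$, $p\in\cF$.

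\begin{lemma}\label{lem:entropy}
For $k\geq0$ we have $S_{k+1}-S_k\leq n+2\log(\sqrt\theta+2^{1-k})$.  Moreover
$\log|\cF|\leq S_\ell+3$.
\end{lemma}

\begin{proof}
Let $\Pi_j$ be the support projection of $\rho_j$.  As $W$ fixes every
$\sigma_p$, it fixes $\Pi_1$ on both sides, and so $\Pi_1\leq W^*W$.  Hence
$t(\Pi_1)\leq D$ and $S_1\leq n$.

Let $Y\in\cM^{\otimes k}\otimes\cM$ be the product of $U$ and $V$, acting on
the factors $B$ and $A$ of the last copy of $\cM$.  These two operators involve
disjoint tensor factors, so Lemma~\ref{lem:tests}(i) gives
\[
 (\omega_p\otimes\id)(Y^*Y)\leq
 Q_p:=\bigl(p+\varepsilon(1-p)\bigr)\otimes
 \bigl(\pi_p+\varepsilon(1-\pi_p)\bigr).
\]
The contraction $Y$ fixes every $\sigma_p^{\otimes(k+1)}$, so
$\Pi_{k+1}\leq Y^*Y$.

Let $\nu\in\cM$ be positive with support $\Pi_1$.  Monotonicity of relative
entropy under the measurement $\{\Pi_{k+1},1-\Pi_{k+1}\}$ gives
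\[
 t\bigl(\rho_{k+1}(\log\rho_{k+1}-\log(\rho_k\otimes\nu))\bigr)
 \geq-\log t\bigl(\Pi_{k+1}(\rho_k\otimes\nu)\bigr).
\]
The left side is $S_k-S_{k+1}-t(\rho_1\log\nu)$.  Therefore
\begin{equation}\label{eq:increment}
 S_{k+1}-S_k\leq-t(\rho_1\log\nu)
 +\log\Bigl(\frac1{|\cF|}\sum_{p\in\cF}t(\nu Q_p)\Bigr).
\end{equation}

Take $\nu=\rho_1$.  By \eqref{eq:balanced},
$t(\sigma_qQ_p)\leq(x_{pq}+2\varepsilon)^2$.  The average of this over $p,q$ is
at most $(\sqrt\theta+2\varepsilon)^2$, which proves the first assertion.

Now take $\nu=\Pi_1$.  Since $Q_p\leq\sigma_p+\varepsilon$, inequality
\eqref{eq:increment} gives $S_{k+1}-S_k\leq\log(1+D2^{-k})$.  These bounds add
up to less than $3$ over $k\geq\ell$.  Finally, by Jensen's inequality and
\eqref{eq:overlaps},
\[
 S_k\geq-\log t(\rho_k^2)
 =-\log\Bigl(|\cF|^{-2}\sum_{p,q\in\cF}x_{pq}^{2k}\Bigr)
 \longrightarrow\log|\cF|\qquad(k\to\infty).\qedhere
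\]
\end{proof}

\begin{lemma}[Approximate copying]\label{lem:copy}
If $2^k\geq32\ell^4/\sqrt\theta$, then $S_\ell\leq S_k+4\ell+2$.
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be a Hilbert space with orthonormal basis
$(\delta_q)_{q\in\cF}$ together with one further vector $\delta_0$.  Define
$J:\cH^{\otimes2k}\to\cH^{\otimes2k}\otimes\cH\otimes\mathcal Z$ and unit
vectors $\eta_p$ by
\[
 J\xi:=\frac1{\sqrt{|\cF|}}\sum_{q\in\cF}VU(\xi\otimes f_q)\otimes\delta_q,
 \qquad
 \eta_p:=F_p\otimes f_p\otimes
 \frac1{\sqrt{|\cF|\theta_p}}\sum_{q\in\cF}x_{pq}\delta_q.
\]
The contraction $VU$ fixes $F_p\otimes f_p$, and so does its adjoint.  This and
Lemma~\ref{lem:tests}(ii) give
\[
 J^*\eta_p=\sqrt{\theta_p}\,F_p,\qquad
 \|JF_p\|\leq\sqrt{\theta_p}+2\varepsilon.
\]

The operator $J$ is a column with entries in $\cM^{\otimes k}$, and so is the
partial isometry $Z_0$ in $J=Z_0|J|$.  Fix a unit vector $f\in\cH$.  Then
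$Z:=Z_0+(1-Z_0^*Z_0)\otimes f\otimes\delta_0$ is an isometry with entries in
$\cM^{\otimes k}$.  The vector $F_p$ lies in the range of $|J|$, and
$Z^*\eta_p=\sqrt{\theta_p}\,|J|^{-1}F_p$, the inverse being taken on that
range.  By Jensen's inequality,
\[
 \langle ZF_p,\eta_p\rangle
 =\sqrt{\theta_p}\,\langle F_p,|J|^{-1}F_p\rangle
 \geq\frac{\sqrt{\theta_p}}{\|JF_p\|}
 \geq1-\frac{2\varepsilon}{\sqrt{\theta_p}}.
\]
Thus $\|ZF_p-\eta_p\|^2\leq8\varepsilon/\sqrt\theta\leq1/(4\ell^4)$.

Apply $Z$ successively $2\ell$ times to the factor $\cH^{\otimes2k}$.  The
image of $F_p$ is within $1/\ell$ of a product vector whose $2\ell$ new factors
$\cH$ all carry $f_p$.  Let $\cM^{\otimes\ell}$ act on these new factors.
Compression by the iterated isometry is a unital completely positive map
$\Psi:\cM^{\otimes\ell}\to\cM^{\otimes k}$, independent of $p$.  The state
$\omega_p\circ\Psi$ is at trace distance at most $1/\ell$ from
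$t(\sigma_p^{\otimes\ell}\,\cdot)$.

The Holevo quantity of the states $\omega_p\circ\Psi$ is at most $S_k$.  To
compare it with $S_\ell$, represent the states by density matrices belonging to
$\cM^{\otimes\ell}\subseteq\End(\cH^{\otimes2\ell})$.  The Holevo quantity is
then the entropy of the mean minus the mean of the entropies.  By the
Fannes--Audenaert inequality \cite{Audenaert}, density matrices of size $d$ at
trace distance $\delta$ have entropies differing by at most $\delta\log d+1$.
Here $d\leq2^{2\ell^2}$ and $\delta\leq1/\ell$, so each of the two terms changes
by at most $2\ell+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
The case $D=1$ is trivial.  Write $\sqrt\theta=2^{-a}$, so that
$0\leq a\leq n/2$.  Put $k:=\lceil a+4\log\ell+5\rceil$ and $L:=k-a$.  Then
$5\leq L\leq4\log\ell+6$.  By Lemma~\ref{lem:entropy},
\[
 S_k\leq\sum_{j=0}^{k-1}\bigl(n-2\min(j,a)+4\bigr).
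\]
Since $\sum_{j<k}\min(j,a)\geq\int_0^{k-1}\min(x,a)\,dx=a^2/2+(L-1)a$, we get
\[
 S_k\leq a(n-a)+L(n-2a)+2a+4k\leq\frac{n^2}4+L^2+3n+4L.
\]
Lemmas~\ref{lem:selection}, \ref{lem:entropy} and~\ref{lem:copy} now yield
\[
 \log|\cL(X)|\leq\log5+2n+3+(4\ell+2)+S_k\leq\frac{n^2}4+Cn
\]
for an absolute constant $C$, because $n\geq1$.  For optimality, take the group
algebra of $(\ZZ/2)^{2r}$ in the category of Hilbert spaces graded by that
group.  It has $D=2^{2r}$ and at least $2^{r^2}$ subalgebras.
\end{proof}

\section{Application to Hopf algebras and finite groups}\label{sec:hopf}

\subsection{Semisimple Hopf algebras}

Let $H$ be a semisimple Hopf algebra over $\CC$ of dimension $h$.  The regular
comodule is a connected separable algebra in $\Corep(H)$.  Its subalgebras are
the left coideal subalgebras, and its endomorphism space has dimension $h$
\cite[Theorem~9.1 and Lemmas~9.3--9.4]{AGP}.

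For the part of Theorem~\ref{thm:hopf} that assumes no unitarity, we use two
results of Skryabin \cite{Skryabin}.  Every left coideal subalgebra $L$ of $H$
is semisimple.  Every left coideal of $H$ that is stable under right
multiplication by $L$ is a free $L$-module.  The argument combines a form of
Landau's identity for two biprojections \cite{Landau} with the polynomial
method for sets with few distances \cite{DGS}.

\begin{proof}[Proof of Theorem~\ref{thm:hopf}]
If $\Corep(H)$ is unitary, apply Theorem~\ref{thm:index} with $I=h$.

In general, let $\lambda$ be the regular character of $H$ divided by $h$.  It
is the normalized integral of $H^*$, so the symmetric form $\lambda(xy)$ is a
comodule map.  This form is nondegenerate on each left coideal subalgebra $K$,
because $K$ is semisimple and $H$ is free over $K$.  The projection $E_K$ onto
$K$ along $K^\perp$ is therefore both a comodule map and a $K$-bimodule map.

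Let $K,L$ be left coideal subalgebras.  Choose dual bases $(u_i)$ and $(u^i)$
of $K$.  The tensor $\sum_iu_i\otimes u^i$ is symmetric and coinvariant.
Coinvariant elements of $H$ are scalars, and applying $\lambda$ identifies the
scalars
\[
 \sum_iu^iu_i=\dim K,\qquad \sum_iu_iE_L(u^i)=\tr(E_KE_L).
\]
Consider $\Theta(x):=\sum_iu_iE_L(u^ix)$.  This map is left $K$-linear and
right $L$-linear, and it takes values in $KL$.  It acts on $KL$ as the scalar
$\Theta(1)=\tr(E_KE_L)$.  By cyclicity of the trace,
$\tr\Theta=\dim K\dim L$.  Hence
\[
 \tr(E_KE_L)\,\dim(KL)=\dim K\,\dim L.
\]

Suppose that $\dim K=\dim L=d$.  By freeness, $\dim(KL)=jd$ for an integer $j$.
We have $j\leq d$ and $jd\leq h$, so $j\leq\sqrt h$.  Moreover $j=1$ exactly
when $K=L$, and $\tr(E_KE_L)=d/j$.  On the $h$-dimensional space of comodule
endomorphisms of $H$, define
\[
 P_K(x):=\prod_{j=2}^{\lfloor\sqrt h\rfloor}
 \Bigl(\tr(E_Kx)-\frac{\tr x}j\Bigr).
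\]
Among subalgebras of dimension $d$, we have $P_K(E_L)\neq0$ if and only if
$K=L$.  These polynomials are thus linearly independent.  They are homogeneous
of degree $\lfloor\sqrt h\rfloor-1$, so there are at most
$h^{\lfloor\sqrt h\rfloor-1}$ of them.  Sum over $1\leq d\leq h$.
\end{proof}

\subsection{Intermediate subgroups}

For finite groups $H\leq G$, take $X$ to be the algebra of functions on $G/H$
in $\operatorname{Rep}(G)$.  Theorem~\ref{thm:index} then recovers the
universal bound of \cite[Corollary~1.2]{PS}.  Theorem~\ref{thm:rank} gives the
following improvement of the bound $2^{D-1}$ in \cite[Corollary~9.6]{AGP}.

\begin{corollary}
If $G$ has $D$ double cosets with respect to $H$, then at most
$D^{\frac14\log D+C}$ subgroups lie between $H$ and $G$.
\end{corollary}

\section{Applications to operator-algebra inclusions}\label{sec:subfactors}

\begin{proof}[Proof of Corollary~\ref{cor:subfactor}]
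The bimodule $X={}_NM_N$ is a connected $Q$-system with $d(X)=[M:N]$ and
$\End(X)=N'\cap M_1$.  Distinct intermediate subfactors give distinct
subalgebras of $X$; see \cite{Bisch} and \cite[\S10]{AGP}.  So
Theorem~\ref{thm:index} applies.  For an outer action of $(\ZZ/2)^n$ on $N$,
the intermediate subfactors of $N\subset N\rtimes(\ZZ/2)^n$ correspond to the
$\cG(2^n)$ subgroups.  Finally, $2^{-n^2/4}\cG(2^n)\to c_2$ along even $n$
\cite[\S4]{PS}.
\end{proof}

The same identification gives
$|\cL(N\subset M)|\leq D^{\frac14\log D+C}$ with $D=\dim(N'\cap M_1)$.

Now let $A_0\subseteq C_0$ be a unital inclusion of $C^*$-algebras with a
faithful conditional expectation $E$ of finite Watatani index.  An intermediate
algebra is \emph{$E$-compatible} if $E$ factors through a conditional
expectation onto it.

\begin{corollary}
If $A_0'\cap C_0=\CC$, then there are at most $\cG(\Ind E)$ intermediate
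$E$-compatible $C^*$-algebras.
\end{corollary}

\begin{proof}
By \cite[\S10.2]{AGP}, $C_0$ is a connected $Q$-system in the unitary tensor
category of dualizable $A_0$--$A_0$ correspondences, with $e^*e=1$ and
$mm^*=\Ind E$.  The compatible intermediates give distinct subalgebras of it.
Its dimension is $\Ind E$ by \eqref{eq:conv-trace}.  Apply
Theorem~\ref{thm:index}.
\end{proof}

\section{Scope, sharpness, and open directions}\label{sec:scope}

\subsection{The hypotheses}

Connectedness cannot be dropped, even if subalgebras are counted up to inner
conjugacy.  The algebra $\CC^n$ in the category of Hilbert spaces has $I=n$ and
$D=n^2$, and its inner automorphisms are trivial.  It has one subalgebra for
each partition of an $n$-element set, hence at least $2^{n-1}$.

Unitarity is used throughout the proofs of Theorems~\ref{thm:index}
and~\ref{thm:rank}, starting with $\|W\|\leq1$.  Outside the unitary setting we
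improve on \cite{AGP} only for semisimple Hopf algebras.

\subsection{Sharpness}

By Theorem~\ref{thm:index}, the value $\cG(I)$ is attained only when $I$ is a
power of two.  We do not determine the exact maximum at other indices.  In
Theorem~\ref{thm:rank}, only the leading coefficient is shown to be optimal.

The bound in \cite{AGP} is stated more precisely as $2^{r_X}$, where $r_X+1$ is
the dimension of the fixed space of $\vee$ for connected $X$.  An involutive
antiautomorphism of a semisimple complex algebra fixes at least a quarter of
its dimension, the smallest ratio being that of the symplectic involution of
$M_2(\CC)$.  Thus $D\leq4(r_X+1)$, and Theorem~\ref{thm:rank} also replaces
$2^{r_X}$ by $2^{(\frac14+o(1))(\log r_X)^2}$.

\subsection{Further questions}

\begin{enumerate}[label=\textup{\arabic*.}]
\item Is $|\cL(X)|\leq\cG(D)$ for every connected $Q$-system?
\item Does the bound $\cG(\dim H)$ hold for every semisimple complex Hopf
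algebra?
\item Bakshi--Das--Liu--Ren \cite[Conjecture~1.4]{BDLR} conjecture that the
number of minimal intermediate subfactors is polynomial in the index.
Corollary~\ref{cor:subfactor} makes it quasi-polynomial, but the conjecture is
not settled here.
\end{enumerate}

\end{document}
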